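\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\av}{av}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\T{\mathbb T}
\def\cD{\mathcal D}
\def\p{\partial}
\def\e{\varepsilon}
\def\ddb{\sqrt{-1}\,\partial\bar\partial}

\begin{document}

\title[Quasi-negative curvature and Ahlfors currents]{Quasi-negative curvature, Ahlfors currents and the canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the canonical bundle of a compact complex manifold is ample if and only if it has positive degree on every Ahlfors current. We deduce ampleness for compact Hermitian manifolds with quasi-negative holomorphic sectional curvature $H$, provided that the bisectional curvature is bounded above by a multiple of $|H|$. Ampleness also follows from negative mixed curvature. No K\"ahler metric is assumed to exist.
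\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a compact connected Hermitian manifold and let $H_g$ be the holomorphic sectional curvature of its Chern connection. Yang and Zheng \cite[Conjecture 1.1(b)]{YZ} conjectured that $K_M$ is ample if $H_g$ is quasi-negative, that is, non-positive on $M$ and negative in all directions at one point. For K\"ahler $g$ this is due to Wu--Yau \cite{WY,WY2}, Tosatti--Yang \cite{TY} and Diverio--Trapani \cite{DT}. Wan \cite{Wan} recently proved it for arbitrary $g$ when $M$ carries some K\"ahler metric.

When $M$ is not known to be K\"ahler, two results are closest to ours. Lee \cite{Lee} used a Hermitian curvature flow to prove ampleness when $g$ is Griffiths non-positive and its first Ricci curvature is negative at a point; see also \cite{LS}. Qin and Tian \cite{QT}, extending a theorem of OpenAI \cite{OAI} on K\"ahler manifolds, proved that every compact hyperbolic manifold has ample canonical bundle. This settles the case $H_g<0$. The first result imposes a sign on all bisectional curvatures, and the second allows $H_g$ no zeros. The following theorem contains both curvature statements.

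\begin{thm}\label{main}
Let $(M,g)$ be a compact Hermitian manifold with $H_g\le0$. Suppose that there are constants $a,b\ge0$ and a Hermitian metric $h$, possibly $g$ itself, such that
\begin{equation}\label{dom}
R^h(X,\bar X,Y,\bar Y)+a\Ric_h(X,\bar X)+bH_g(X)\le0
\end{equation}
whenever $|X|_g=|Y|_h=1$. Then exactly one of the following holds.
\begin{enumerate}
\item $K_M$ is ample.
\item Through every point of $M$ there is an entire curve $f:\C\to M$ with $|f'|_g\equiv1$, $\nabla_zf'\equiv0$, $H_g(f')\equiv0$ and $R^h(f',\bar f',\cdot,\cdot)\equiv0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{main-2}
In Theorem \ref{main}, suppose that $H_g$ or $\Ric_h$ is negative at one point. Then $K_M$ is ample, so $M$ is projective and has a K\"ahler--Einstein metric with negative Ricci curvature.
\end{cor}

Lee's ampleness theorem is the case $h=g$, $a=b=0$. If $H_g<0$, then \eqref{dom} holds for large $b$. More generally, $b$ is arbitrary, so \eqref{dom} restricts the curvature only near the directions in which $H_g$ vanishes. For example, a metric with quasi-negative $H_g$ is covered as soon as it is Griffiths non-positive near the set where $H_g$ fails to be negative. The second alternative occurs on the non-K\"ahler Chern flat quotients of $SL(2,\C)$.

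Condition \eqref{dom} is necessary for ampleness: take $h$ K\"ahler--Einstein and $a$ large. However, we have not been able to derive it from quasi-negativity alone, so the full conjecture of Yang and Zheng is not proved here; see Remark \ref{gap}.

The proof rests on a criterion which involves no curvature. Ahlfors currents are recalled in Definition \ref{def-A}.

\begin{thm}\label{crit}
The canonical bundle of a compact complex manifold $M$ is ample if and only if $K_M\cdot T>0$ for every Ahlfors current $T$ on $M$.
\end{thm}

A compact manifold is hyperbolic exactly when it has no Ahlfors current \cite{Duval}. Thus Theorem \ref{crit} contains \cite[Theorem A]{QT}, and it turns that sufficient condition into a characterization. It also extends the theorem of Chu--Lee--Tam \cite{CLT} on negative mixed curvature from K\"ahler metrics to all Hermitian manifolds.

\begin{cor}\label{mixed}
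Let $(M,g)$ be a compact Hermitian manifold. If there are $\alpha,\beta\ge0$ with $\alpha\Ric_g(X,\bar X)+\beta H_g(X)<0$ for all unit vectors $X$, then $K_M$ is ample.
\end{cor}

We maximize functionals on holomorphic discs and test the maximum against frames which are unitary on the boundary. This method comes from \cite{OAI} and was developed in \cite{LSWZ,QT}. Proposition \ref{volume} is modelled on the volume estimate of \cite{QT}, and we pass from it to bigness as they do. Without hyperbolicity there is no derivative bound for discs, and rational curves may bubble off. We handle this by a different penalty, a recentring argument and a frame estimate valid for all discs. The same estimate gives a strong maximum principle for flat entire curves, which replaces the one along the flow in \cite{Lee}.

Section \ref{s2} contains preliminaries and Section \ref{s3} the frame estimate. Theorem \ref{crit} is proved in Section \ref{s4}, Corollary \ref{mixed} in Section \ref{s5}, and Theorem \ref{main} in Section \ref{s6}.

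\section{Chern connection and holomorphic discs}\label{s2}

In this section we fix notation and record the facts about discs that we need. Norms refer to $g$ unless another metric is indicated. Constants $C,c>0$ depend only on $(M,g)$, while $C_h$ may also depend on $h$.

The Chern curvature and the first Ricci curvature are
$$R_{i\bar jk\bar l}=-\p_i\p_{\bar j}g_{k\bar l}+g^{p\bar q}\p_ig_{k\bar q}\p_{\bar j}g_{p\bar l},\qquad \Ric_{i\bar j}=-\p_i\p_{\bar j}\log\det g,$$
and $H(X)=R(X,\bar X,X,\bar X)/|X|^4$. If $f$ is a holomorphic curve and $s$ is a holomorphic section of $f^*T^{1,0}M$, then
\begin{equation}\label{bochner}
\begin{split}
(|s|^2)_{z\bar z}&=|\nabla_zs|^2-R(f',\bar f',s,\bar s),\\
(\log|s|^2)_{z\bar z}&\ge-R(f',\bar f',s,\bar s)/|s|^2.
\end{split}
\end{equation}
For a holomorphic frame, $(\log|e_1\wedge\dots\wedge e_n|^2)_{z\bar z}=-\Ric(f',\bar f')$.

Let $\D$ be the unit disc, $\T=\p\D$ and $d\lambda=dx\,dy/\pi$. We write $\av$ for the mean over $\T$, $\|\cdot\|$ for the corresponding $L^2$ norm, and $\mathcal H^2$ for the Hardy space. Put $G=\log|z|^{-2}$ and $P(z,\zeta)=(1-|z|^2)/|\zeta-z|^2$. Green's formula gives
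\begin{equation}\label{green}
\int_\D Gu_{z\bar z}\,d\lambda=\av u-u(0),\qquad \int_\D u_{z\bar z}\,d\lambda=\tfrac12\av\p_ru.
\end{equation}
If $u|_\T=0$, it also gives $\frac12\p_ru(\zeta)=\int_\D P(z,\zeta)u_{z\bar z}\,d\lambda$.

A \emph{smooth disc} is a map to $M$ which is holomorphic near $\overline\D$. Let $\cD$ be the set of continuous maps $f:\overline\D\to M$ which are holomorphic on $\D$ and have boundary values in $W^{1,2}(\T)$. For $f\in\cD$ put $f_r(z)=f(rz)$ and
$$A(f)=\int_\D|f'|^2d\lambda,\qquad Q(f)=\int_\D\Ric(f',\bar f')\,d\lambda,$$
$$L(f)=\av|f'|,\qquad E(f)=\av|f'|^2.$$
Let $\hat A$ and $\hat Q$ be the first two integrals with the weight $G$ inserted. We write $Q_h,\hat Q_h$ when $\Ric_h$ is used. Note that
\begin{equation}\label{radial}
\begin{gathered}
\hat A(f)=\int_0^12A(f_r)\frac{dr}r,\qquad \hat Q(f)=\int_0^12Q(f_r)\frac{dr}r,\\
r\frac{d}{dr}A(f_r)=2E(f_r).
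\end{gathered}
\end{equation}

\begin{defn}\label{def-A}
An Ahlfors sequence is a sequence of non-constant smooth discs with $L(f_k)/A(f_k)\to0$. An Ahlfors current is a weak limit $T$ of the currents $(f_k)_*[\D]/A(f_k)$ along such a sequence.
\end{defn}

Such a current is non-zero, positive and closed. Its degree $K_M\cdot T$ is a positive multiple of $-\lim Q(f_k)/A(f_k)$.

By Forstneri\v c \cite[Theorem 1.2]{For}, the graph of $f\in\cD$ has a neighbourhood in $\C\times M$ which is fibrewise biholomorphic to an open set in a vector bundle over a neighbourhood of $\overline\D$. We may take this bundle trivial. Thus $f(z)=\Psi(z,u(z))$, where $\Psi$ is holomorphic near the graph of $u:\overline\D\to\C^n$, each $\Psi(z,\cdot)$ is injective, and $u'\in\mathcal H^2$. In particular, the functionals above are the limits of their values on $f_r$ as $r\to1$.

We call $s=\p_w\Psi(z,u)\sigma$ an \emph{admissible field} if $\sigma:\D\to\C^n$ is holomorphic with $\sigma'\in\mathcal H^2$. It generates the family $f^t=\Psi(z,u+t\sigma)$ in $\cD$, for small $t\in\C$. As in \cite{LSWZ}, we use these families for variations. We write $\p_t$ and $\Box=\p_t\p_{\bar t}$ for derivatives of a functional at $t=0$.

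\begin{lma}\label{variation}
For an admissible field $s$ and a Hermitian metric $h$,
$$\Box\hat Q_h=\av\Ric_h(s,\bar s)-\Ric_h(s,\bar s)(0).$$
Suppose that $S\ge1$, $E(f)\le S^2$, $|s|\le K$ on $\T$ and $\|\nabla_zs\|\le KS$. Then
$$|\p_tE|+|\Box E|\le C_KS^2,\qquad |\p_tQ|+|\Box Q|\le C_KS.$$
\end{lma}

\begin{proof}
The pull-back $\alpha$ of a Ricci form by $F(z,t)=f^t(z)$ is closed. Hence $\p_t\alpha_{z\bar z}=\p_z\alpha_{t\bar z}$ and $\p_t\p_{\bar t}\alpha_{z\bar z}=\p_z\p_{\bar z}\alpha_{t\bar t}$. Integrate over $|z|<r$ using \eqref{green}, and let $r\to1$. This gives the first formula, together with
$$|\p_tQ|\le C\av|s||f'|,\qquad |\Box Q|\le C\av\big(|s||\nabla_zs|+|f'||s|^2\big).$$
For $E$, apply \eqref{bochner} in the variable $t$ to the section $\p_zF$. The fields $\nabla_t\p_zF$ and $\nabla_zs$ differ by a torsion term of size at most $C|s||f'|$.
\end{proof}

Put $U(p,r)=\D\cap\{|z-p|<r\}$. We use Lelong's monotonicity inequality in the following form. Let $f$ be holomorphic on a bounded plane domain $V$ and continuous on $\overline V$, with small area $\mathcal A$. Then $f(V)$ lies within distance $C\mathcal A^{1/2}$ of $f(\p V)$.

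\begin{lma}\label{small}
There is $\e_0>0$ with the following property. Let $f\in\cD$, $p\in\overline\D$ and $r\le1$ satisfy
$$\int_{U(p,r)}|f'|^2d\lambda\le\e_0,\qquad r\int_{\T\cap\{|z-p|<r\}}|f'|^2d\theta\le\e_0.$$
Then $f(U(p,r/2))$ lies in a chart of a fixed finite atlas, and
$$\int_{U(p,r/4)}|f'|^4d\lambda\le Cr^{-2}.$$
If $|p|+r\le1$, then also $|f'(p)|\le C/r$. Finally, $A(f)\le\e_0$ implies $A(f)\le CE(f)$.
\end{lma}

\begin{proof}
For some $r_1\in(3r/4,r)$, the image of $\p U(p,r_1)$ has length at most $C\e_0^{1/2}$. By monotonicity, $f(U(p,r_1))$ lies in a chart. Apply Cauchy's formula to $f'$ on $U(p,r_1)$. The arc inside $\D$ contributes at most $C/r$ on $U(p,r/4)$. The arc on $\T$ contributes a function of $\mathcal H^2$ norm at most $Cr^{-1/2}$. Since $\mathcal H^2\subset L^4(\D)$, the first assertions follow.

The last assertion is trivial if $E(f)\ge\e_0$. Otherwise $f(\D)$ lies in a chart, and the Euclidean norm of $f'$ is subharmonic.
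\end{proof}

\begin{lma}\label{compact}
Let $f_k\in\cD$ have bounded $A$ and $E$. After passing to a subsequence, there are $f\in\cD$ and a finite set $\Sigma\subset\overline\D$ such that:
\begin{enumerate}
\item $f_k\to f$ uniformly on $\T$, and $E(f)\le\liminf E(f_k)$;
\item $f_k\to f$ uniformly and in $W^{1,2}$ on compact subsets of $\overline\D\setminus\Sigma$;
\item the weak limit of $|f_k'|^2d\lambda$ has an atom at each point of $\Sigma$.
\end{enumerate}
\end{lma}

\begin{proof}
We may assume that the boundary loops converge uniformly and weakly in $W^{1,2}$, and that the area measures converge weakly. Let $\Sigma$ be the set of atoms of mass at least $\e_0$. Off $\Sigma$, Lemma \ref{small} gives local $W^{1,4}$ bounds up to $\T$. Together with interior estimates, these give (2) for a limit $f$ of finite area.

Let $p\in\Sigma$. Since the area is finite, there are $r_j\to0$ such that the images of $\D\cap\{|z-p|=r_j\}$ have length tending to zero. Monotonicity on the regions between these arcs shows that $f$ extends continuously to $p$. Hence $f\in\cD$.
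\end{proof}

\section{Holomorphic frames along a disc}\label{s3}

In this section we construct the fields used in all second variations. A frame which is unitary on $\T$ may have a large derivative there. We correct this by a scalar outer function, at a bounded cost at the centre. Below, $|R^h(X,\bar X)|$ is the operator norm of the curvature endomorphism.

\begin{prop}\label{frame}
Let $h$ be a Hermitian metric. Suppose that $f\in\cD$ and $S\ge1$ satisfy
$$E(f)\le S^2,\qquad \int_{|z|>1-1/S}|f'|^2d\lambda\le S,\qquad \int_\D|R^h(f',\bar f')|\,d\lambda\le S.$$
Then there are admissible fields $s_1,\dots,s_n$ such that
\begin{enumerate}
\item $|\sum c_is_i|_h\le|c|$ on $\T$ for all $c\in\C^n$;
\item $\|\nabla_zs_i\|\le C_hS$;
\item $\log|s_1\wedge\dots\wedge s_n|_h^2(0)\ge\hat Q_h(f)-1$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof all constants may depend on $h$. By (1), it makes no difference in (2) whether we use the connection of $g$ or of $h$, and we use that of $h$.

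It suffices to treat smooth discs satisfying the hypotheses up to a factor $2$. Indeed, we can then apply the result to $f_r$ and write the fields in the chart $\Psi$. Their coefficients are bounded in $W^{1,2}(\T)$. A subsequence converges weakly there and uniformly on $\overline\D$, and (1)--(3) pass to the limit.

\medskip\noindent{\bf Step 1: the unitary frame.}
Every smooth positive definite matrix function on $\T$ equals $\gamma^*\gamma$, where $\gamma$ is holomorphic on $\D$, and smooth and invertible on $\overline\D$ \cite[Theorem 8.1.1]{PS}. So $f^*T^{1,0}M$ has a holomorphic frame $e_1,\dots,e_n$ which is $h$-unitary on $\T$. By \eqref{green},
\begin{equation}\label{det}
\log|e_1\wedge\dots\wedge e_n|_h^2(0)=\hat Q_h(f).
\end{equation}
Put $k=|R^h(f',\bar f')|$ and
$$B(\zeta)=\int_\D P(z,\zeta)\big(k+1_{\{|z|>1-1/S\}}|f'|^2\big)d\lambda.$$
This is a bounded function on $\T$ with $\av B\le CS$.

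Let $\mathcal A$ be the matrix of $z\nabla_z$ in the frame $e$, on $\T$. It is Hermitian, because $\nabla_\theta e=\sqrt{-1}z\nabla_ze$ and the frame is unitary. Let $v$ solve $v_{z\bar z}=-k$, $v|_\T=0$. For $|c|=1$, \eqref{bochner} gives $\log|\sum c_ie_i|_h^2\le v$, with equality on $\T$. Comparing normal derivatives, we get $\mathcal A\ge-B$. Also
$$\operatorname{tr}\mathcal A=\tfrac12\p_r\log|e_1\wedge\dots\wedge e_n|_h^2=-\int_\D P\Ric_h(f',\bar f')\,d\lambda\le nB.$$
Therefore
\begin{equation}\label{grad-e}
|\nabla_ze_i|_h\le2nB\quad\text{on }\T.
\end{equation}

\medskip\noindent{\bf Step 2: a local scale on $\T$.}
Let $I(\zeta,r)$ be the arc of length $2r$ centred at $\zeta$. Fix a small $\e_1>0$, and let $K\ge1$ be chosen below. Define $\rho(\zeta)$ as the largest $r\le1/(KS)$ such that
$$\int_{I(\zeta,r)}B\,d\theta\le\e_1,\qquad r\int_{I(\zeta,r)}|f'|^2d\theta\le\e_1.$$
Then $\rho$ is positive and $1$-Lipschitz. By the theorems of Fubini and Chebyshev, $|\{\rho<t\}|\le CtS$ for $t\le1/(KS)$. So $m=-\log(KS\rho)\ge0$ satisfies $|\{m>x\}|\le Ce^{-x}/K$ for $x\ge0$. We fix $K$ so that
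\begin{equation}\label{m}
4n\av m\le1,\qquad \|m\|\le C.
\end{equation}

We claim that, with $\rho=\rho(\zeta)$,
\begin{equation}\label{B-local}
\int_{I(\zeta,\rho/16)}B^2d\theta\le C/\rho.
\end{equation}
The arc $I(\zeta,\rho)$ has harmonic measure at least $c$ from each point of $U(\zeta,\rho/2)$. So the area of $f$ on $U(\zeta,\rho/2)$ is at most $C\e_1$. By Lemma \ref{small}, $\int_U|f'|^4d\lambda\le C\rho^{-2}$, where $U=U(\zeta,\rho/8)$.

Split $B=B_1+B_2$ into the integrals over $U$ and over $\D\setminus U$. If $\chi\ge0$ on $\T$ has harmonic extension $\tilde\chi$, then
$$\av(\chi B_1)\le C\int_U\tilde\chi|f'|^2d\lambda\le C\rho^{-1}\|\tilde\chi\|_{L^2(U)}\le C\rho^{-1/2}\|\chi\|.$$
Thus $\|B_1\|^2\le C/\rho$. For $z\notin U$, the values of $P(z,\cdot)$ on $I(\zeta,\rho/16)$ are comparable. Hence $B_2\le C\rho^{-1}\int_{I(\zeta,\rho)}B\le C/\rho$ on that arc. This proves \eqref{B-local}.

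Multiply \eqref{B-local} by $\rho(\zeta)$ and integrate in $\zeta$. Since $\rho$ is $1$-Lipschitz, we obtain
\begin{equation}\label{B-global}
\|\rho B\|\le C.
\end{equation}

\medskip\noindent{\bf Step 3: the outer function.}
Let
$$\Phi_m(z)=\av_\zeta\frac{\zeta+z}{\zeta-z}\,m(\zeta),\qquad q=e^{-2\Phi_m}.$$
On $\T$ we have $|q|=(KS\rho)^2\le1$. So $\|qB\|\le CS$ by \eqref{B-global}, and $|q(0)|^{2n}\ge e^{-1}$ by \eqref{m}. Since $m$ is Lipschitz, $q'\in\mathcal H^2$.

To estimate $q'$, let $\T_j=\{j\le m<j+1\}$ and write $m=m_1+m_2$ with $m_1=\min(m,j+2)$. The Lipschitz constant of $m_1$ is at most $CSe^j$, so $\|\Phi_{m_1}'\|\le CSe^j$. The support of $m_2$ is at distance at least $ce^{-j}/S$ from $\T_j$, and the kernel defining $\Phi'_{m_2}$ has modulus $2|\zeta-z|^{-2}$. Young's inequality gives $\|\Phi'_{m_2}\|_{L^2(\T_j)}\le CSe^j\|m\|$. As $|q|\le e^{-2j}$ on $\T_j$, we get $\|q'\|_{L^2(\T_j)}\le CSe^{-j}$. Summing over $j\ge0$ gives $\|q'\|\le CS$.

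By \eqref{det} and \eqref{grad-e}, the fields $s_i=qe_i$ satisfy (1)--(3).
\end{proof}

\section{A criterion for ampleness}\label{s4}

In this section we prove Theorem \ref{crit}. Assume that $K_M\cdot T>0$ for all Ahlfors currents. Then there are $\e,C_0>0$ such that
\begin{equation}\label{iso}
Q(f)+\e A(f)\le C_0L(f)
\end{equation}
for all smooth discs. Indeed, suppose that $f_k$ violates \eqref{iso} with $\e=1/k$ and $C_0=k$. Since $|Q|\le CA$, the $f_k$ form an Ahlfors sequence, and any limit has $K_M\cdot T\le0$.

By approximation and the Riemann mapping theorem, \eqref{iso} also holds for $f\in\cD$ and for its restrictions to the small domains $U(p,r)$ used below. The main step is the following estimate.

\begin{prop}\label{volume}
Assume \eqref{iso}. There is $C_1$, depending only on $(M,g)$, with the following property. If $h$ is a Hermitian metric with $\Ric_h\ge-h$ and $\det h=e^\varphi\det g$, then
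$$D(f):=\hat Q(f)-\av(\varphi\circ f)\le C_1\qquad\text{for all }f\in\cD.$$
In particular, $\varphi\ge-C_1$.
\end{prop}

We first draw some consequences from \eqref{iso}. Put
$$\Gamma(f)=\log(1+|f'(0)|^2).$$

\begin{lma}\label{smt}
Assume \eqref{iso} and let $f\in\cD$.
\begin{enumerate}
\item[(a)] $\hat Q(f)+\frac\e2\hat A(f)\le C\log(1+A(f))$.
\item[(b)] $\hat Q(f_r)+\frac\e4\hat A(f_r)\le C$ for some $r\in[\frac12,\frac34]$.
\item[(c)] $\Gamma(f)\le C(1+\hat A(f_{1/2}))$.
\item[(d)] In Lemma \ref{compact}, $\limsup Q(f_k)\le Q(f)$. If $0\notin\Sigma$, then also $\limsup\hat Q(f_k)\le\hat Q(f)$.
\end{enumerate}
\end{lma}

\begin{proof}
We have $Q+\frac\e2A\le CE/(1+A)$. For $A\ge\e_0$ this follows from \eqref{iso} and $C_0L\le\frac\e2A+CE/A$. For $A\le\e_0$ it follows from Lemma \ref{small}. Applying it to $f_r$ and integrating with \eqref{radial} gives (a).

The function $x(r)=1+\hat A(f_r)$ satisfies $x'\ge2A(f_r)$. Since $1/x\le1$, there is $r\in[\frac12,\frac34]$ with $A(f_r)\le3x(r)^2$. Then (b) follows from (a).

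By Lemma \ref{small}, $A(f_r)>\e_0$ for $C/|f'(0)|<r\le\frac12$. Now (c) follows from \eqref{radial}.

For (d), we may assume that $\Ric(f_k',\bar f_k')d\lambda$ converges weakly. The limit is $\Ric(f',\bar f')d\lambda$ plus atoms on $\Sigma$, and it suffices to show that the atoms are non-positive. Let $p\in\Sigma$ and let $r$ be small. There is $r_k\in(r^2,r)$ such that $f_k(\p U(p,r_k))$ has length at most $C'|\log r|^{-1/2}$, with $C'$ independent of $k$ and $r$. By \eqref{iso},
$$\int_{U(p,r_k)}\Ric(f_k',\bar f_k')\,d\lambda\le CC'|\log r|^{-1/2}.$$
The area of $f_k$ on $U(p,r)\setminus U(p,r^2)$ converges to that of $f$. Let $k\to\infty$ and then $r\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{volume}]
Let $\Theta(x)=x+\sqrt{1+x^2}$. This function is positive and increasing, $\Theta(x)\ge x$, and $\Theta'$ and $\Theta\Theta''$ are bounded. Put
$$W(f)=1+E(f)+\Theta(-Q(f))^2.$$
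By \eqref{iso}, $A^2\le CW$. By Lemma \ref{smt}(c), we can fix $\kappa\in(0,1]$ with
\begin{equation}\label{kappa}
\kappa\Gamma(f)\le C+\tfrac\e8\hat A(f_{1/2}).
\end{equation}
For $\delta,\eta\in(0,1]$, consider
$$J_\delta(f)=D(f)+\kappa\Gamma(f)-\delta W(f)^\eta,\qquad j_\delta=\sup_{\cD}J_\delta.$$
The centre $f(0)$ is not prescribed. By Lemma \ref{smt}(a), $D+\kappa\Gamma\le C\log W+C_h$. So $j_\delta$ is finite, and $W$ is bounded along any maximizing sequence.

\medskip\noindent{\bf Step 1: recentring.}
Suppose that $J_\delta(f)\ge j_\delta-1$, and put $\xi=\delta W(f)^\eta$. We claim that
\begin{equation}\label{centre}
\hat A(f_{1/2})+\Gamma(f)\le C_2(1+\eta\xi),
\end{equation}
where $C_2$ does not depend on $h,\delta,\eta$.

Choose $r$ as in Lemma \ref{smt}(b), and let $\mu_p(z)=(z+p)/(1+\bar pz)$. The function $p\mapsto D(f\circ\mu_p)$ is the Green potential of $\Ric(f',\bar f')$ minus a harmonic function. Hence
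$$D(f)=\hat Q(f_r)+\av_\zeta D(f\circ\mu_{r\zeta}).$$
The functional $Q$ is M\"obius invariant and $|\mu_{r\zeta}'|\le7$, so $W(f\circ\mu_{r\zeta})\le7W(f)$. Therefore
$$D(f\circ\mu_{r\zeta})\le j_\delta+7^\eta\xi\le D(f)+\kappa\Gamma(f)+1+6\eta\xi.$$
It follows that $-\hat Q(f_r)\le\kappa\Gamma(f)+1+6\eta\xi$. Combining this with \eqref{kappa} and Lemma \ref{smt}(b), (c) proves \eqref{centre}. From now on we fix $\eta$ with $(2n+1)C_2\eta\le\frac12$.

\medskip\noindent{\bf Step 2: existence of a maximizer.}
Apply Lemma \ref{compact} to a maximizing sequence. By \eqref{centre} its area measures do not concentrate at $0$, so $0\notin\Sigma$. Thus $\Gamma(f_k)$ and $\av(\varphi\circ f_k)$ converge to the corresponding values for the limit $f$. By Lemma \ref{smt}(d), $W(f)\le\liminf W(f_k)$ and $\hat Q(f)\ge\limsup\hat Q(f_k)$. So $f$ maximizes $J_\delta$.

\medskip\noindent{\bf Step 3: second variation.}
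Apply Proposition \ref{frame} to $f$ with $S=C_hW^{1/2}$, and vary $f$ by the fields $zs_i$. The centre stays fixed, and the derivative at $0$ becomes $f'(0)+ts_i(0)$.

Since $D=\hat Q_h-\varphi(f(0))$, Lemma \ref{variation} and $\Ric_h\ge-h$ give $\Box D\ge-1$. The same lemma gives $\Box W\le C_hW$, and so $\Box W^\eta\le C_hW^\eta$. Also $\Box\Gamma\ge e^{-2\Gamma}|s_i(0)|^2$.

Measured with $g$, property (3) reads $\log|s_1\wedge\dots\wedge s_n|^2(0)\ge D-1$. By Hadamard's inequality, $\sum_i|s_i(0)|^2\ge ne^{(D-1)/n}$. Summing the inequalities $\Box J_\delta\le0$ over $i$, we obtain
$$\kappa\,e^{(D-1)/n-2\Gamma}\le1+C_h\xi.$$
By \eqref{centre} and the choice of $\eta$,
\begin{equation}\label{key}
D(f)+\kappa\Gamma(f)\le C_1+\tfrac12\xi+n\log(1+C_h\xi),
\end{equation}
where $C_1$ does not depend on $h$ or $\delta$.

\medskip\noindent{\bf Step 4: removing the penalty.}
Comparison with a constant disc gives $\xi\le D(f)+\kappa\Gamma(f)+C_h$. By \eqref{key}, $\xi$ and $j_\delta$ are bounded above independently of $\delta$. So $j_\delta$ increases to a finite limit as $\delta\downarrow0$. Since $j_{\delta/2}\ge j_\delta+\xi/2$, we have $\xi\to0$. Now \eqref{key} gives $\lim j_\delta\le C_1$, and therefore $D\le C_1$ on all of $\cD$.
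\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
An ample class is positive on every non-zero closed positive current of bidimension $(1,1)$. For the converse we may assume \eqref{iso}. Let $\omega$ be the form of $g$.

\medskip\noindent{\bf $K_M$ is nef.}
Taking for $h$ a large multiple of $g$ in Proposition \ref{volume}, we see that $\hat Q\le C$. So $\psi(x)=-\sup\{\hat Q(f):f(0)=x\}$, with $f$ ranging over smooth discs, is bounded.

The Poletsky--Rosay theorem \cite{Rosay} says that, for a continuous function $\chi$ on a connected complex manifold, $y\mapsto\inf\{\av\chi\circ F:F(0)=y\}$ is plurisubharmonic or identically $-\infty$. Here $F$ ranges over smooth discs. Apply it to $\chi=\log|\cdot|^2$ on the complement of the zero section in $K_M^{-1}$. By \eqref{green} the envelope is $\chi+\psi$. Hence $-\Ric+\ddb\psi\ge0$; compare \cite[Theorem 1.2]{LSWZ}.

This current has zero Lelong numbers. By \cite[Corollary 6.4]{Dem92}, for each $t\in(0,1]$ there is a smooth $\psi_t$ with $t\omega-\Ric+\ddb\psi_t>0$.

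\medskip\noindent{\bf $K_M$ is big.}
For a Hermitian form $\omega'$ and a smooth volume form $\Omega$, the equation $(\omega'+\ddb u)^n=e^u\Omega$ has a smooth solution with $\omega'+\ddb u>0$ \cite{Cherrier}. So there are smooth $\varphi_t$ with
$$\omega_t=t\omega-\Ric+\ddb\varphi_t>0,\qquad \omega_t^n=e^{\varphi_t}\omega^n.$$
The first Ricci form of $\omega_t$ is $t\omega-\omega_t\ge-\omega_t$. Proposition \ref{volume} gives $\varphi_t\ge-C_1$, and the maximum principle gives $\varphi_t\le C$.

In a chart, $\omega_t\le\ddb(\varphi_t+C|w|^2)$. The Chern--Levine--Nirenberg inequality therefore gives $\int_M\omega_t^{n-1}\wedge\omega\le C$. Now $\theta_t=\omega_t-t\omega$ is a curvature form of $K_M$. Let $M_t$ be the set where it is non-degenerate with at most one negative eigenvalue. The pointwise inequality $1_{M_t}\theta_t^n\ge\omega_t^n-nt\,\omega_t^{n-1}\wedge\omega$ \cite[\S12]{Dem96} shows that $\int_{M_t}\theta_t^n>0$ for small $t$. By the holomorphic Morse inequalities \cite{Dem85}, $K_M$ is big.

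\medskip\noindent{\bf $K_M$ is ample.}
Now $M$ is Moishezon. Let $\pi:\tilde M\to M$ be a smooth projective modification. The section ring of $\pi^*K_M$ is the canonical ring of $\tilde M$, which is finitely generated \cite{BCHM}. A nef and big line bundle with finitely generated section ring is semi-ample \cite[Theorem 2.3.15]{Laz}. So a multiple of $K_M$ defines a bimeromorphic morphism $\phi:M\to N$ onto the canonical model.

Since $N$ has canonical singularities, the fibres of $\phi\circ\pi$ are rationally chain connected \cite[Corollary 1.5]{HM}. A positive-dimensional fibre of $\phi$ would thus contain a rational curve of canonical degree zero. But \eqref{iso}, applied to discs exhausting $\mathbb P^1$ minus a point, shows that every rational curve has positive canonical degree. Hence $\phi$ is an isomorphism and $K_M$ is ample.
\end{proof}

\section{Curvature along Ahlfors sequences}\label{s5}

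In this section we relate Theorem \ref{crit} to curvature. For a non-constant smooth disc $f$, put
$$y=1-|z|^2,\qquad V=\log(y|f'|),\qquad \Omega_t=\{V>t\}.$$
Part (b) below is a form of McQuillan's tautological inequality. The proof is a classical level set argument.

\begin{lma}\label{taut}
Along any Ahlfors sequence, with $A=A(f_k)$:
\begin{enumerate}
\item[(a)] $\int_{\D\setminus\Omega_t}|f'|^2d\lambda=o(A)$ for each fixed $t$;
\item[(b)] $-\int_\D H(f')|f'|^2d\lambda\le o(A)$;
\item[(c)] if $H\le0$, then $\int_{\Omega_0}|\nabla V|^2d\lambda=o(A)$.
\end{enumerate}
\end{lma}

\begin{proof}
Choose $K\ge0$ with $H\le2K$. Put
$$m(t)=\int_{\Omega_t}y^{-2}d\lambda,\qquad F(t)=\frac1{4\pi}\int_{\p\Omega_t}|\nabla V|\,ds.$$
The set $\Omega_t$ is relatively compact in $\D\cap\{f'\ne0\}$, where $V_{z\bar z}\ge-y^{-2}-\frac12H|f'|^2$. So for regular values $t$,
\begin{equation}\label{flux}
0\le F(t)\le m(t)+\tfrac12\int_{\Omega_t}H|f'|^2d\lambda\le m(t)+KA.
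\end{equation}
Since $y^{-2}=(-\log y)_{z\bar z}$, we have $m\le\frac1{2\pi}\int_{\p\Omega_t}y^{-1}ds$. The coarea formula and the Cauchy--Schwarz inequality then give
$$m^2\le-m'F\le-m'(m+KA)$$
almost everywhere. As $m$ is non-increasing, so is $\log m-KA/m+t$ on the interval where $m>0$.

Writing $d\lambda=dy\,d\theta/2\pi$, we find $\limsup_{t\to-\infty}e^tm(t)\le L$. Hence $m\le Le^{-t+KA/m}$, and for every $\eta>0$,
$$m(t)\le\eta A+Le^{-t+K/\eta}.$$
In particular $m(t)=o(A)$ for fixed $t$. Moreover,
$$\int_{\D\setminus\Omega_t}|f'|^2d\lambda\le\int_{-\infty}^t2e^{2x}m(x)\,dx\le\eta e^{2t}A+2Le^{t+K/\eta},$$
which proves (a). Part (b) follows from (a) and \eqref{flux}, with a regular value $t\in[0,1]$. If $H\le0$ we may take $K=0$, and then $\int_{\Omega_0}|\nabla V|^2d\lambda=4\int_0^\infty F\,dt\le4L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mixed}]
By compactness and Lemma \ref{taut}(b), there is $c>0$ such that $\alpha Q\le-cA+o(A)$ along any Ahlfors sequence. If $\alpha=0$, there is no such sequence. If $\alpha>0$, every Ahlfors current has $K_M\cdot T>0$. In both cases Theorem \ref{crit} applies.
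\end{proof}

For the rest of the paper we assume the hypotheses of Theorem \ref{main}, and constants may depend on $h,a,b$. Put $\beta=2nb+3$ and
$$\nu(X)=-\Ric_h(X,\bar X)-\beta H(X)|X|^2.$$
Tracing \eqref{dom} in $Y$ gives $\Ric_h(X,\bar X)\le nb|H(X)||X|^2$. Hence
\begin{equation}\label{nu}
\nu(X)\ge|\Ric_h(X,\bar X)|+|H(X)||X|^2,\qquad |R^h(X,\bar X)|\le C\nu(X).
\end{equation}
The second inequality holds because the eigenvalues of $R^h(X,\bar X)$ are at most $(a+b)\nu(X)$, while their sum is at least $-\nu(X)$.

\begin{defn}
A null line is an entire curve $f$ with $|f'|\equiv1$ and $\nu(f')\equiv0$.
\end{defn}

\begin{lma}\label{exist}
If $K_M$ is not ample, then $M$ contains a null line.
\end{lma}

\begin{proof}
By Theorem \ref{crit} there is an Ahlfors sequence $f_k$ with $Q\ge-o(A)$. By Stokes' theorem, $Q_h=Q+O(L)$. So by Lemma \ref{taut}, the measures
$$\mu_k=\big(\nu(f_k')+|\nabla V_k^+|^2\big)d\lambda,\qquad V_k^+=\max(V_k,0),$$
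have total mass $o(A)$. Choose $t_k\to\infty$ and $\eta_k\to0$ so slowly that $\Omega_{t_k}$ carries half of the area of $f_k$ and $\mu_k(\D)=o(\eta_kA)$. By the Besicovitch covering theorem, for large $k$ there is $z_k\in\Omega_{t_k}$ such that
\begin{equation}\label{good}
\mu_k(U)\le\eta_k\int_U|f_k'|^2d\lambda
\end{equation}
for every round disc $U\subset\D$ centred at $z_k$.

Fix $S>0$ and put $y_k=y(z_k)$. Since $H\le0$, the function $|f_k'|^2$ is subharmonic. So there is $r_k\le Se^{-t_k}y_k$ such that $F_k(z)=f_k(z_k+r_kz)$ has $A(F_k)=S^2$. Let $v_k(z)=V_k^+(z_k+r_kz)$. Because $r_k/y_k\to0$,
$$(r_k/y_k)^2e^{2v_k}-|F_k'|^2\to0\quad\text{in }L^1(\D).$$
By \eqref{good}, the Dirichlet integral of $v_k$ tends to zero. Trudinger's inequality gives $e^{2(v_k-\bar v_k)}\to1$ in $L^1(\D)$, where $\bar v_k$ is the mean of $v_k$. Hence $|F_k'|^2\to S^2$ in $L^1(\D)$.

By subharmonicity, a subsequence of $F_k$ converges locally uniformly to a map $F$ with $|F'|\equiv S$. By \eqref{good}, $\nu(F')\equiv0$. The maps $F(z/S)$ subconverge to a null line as $S\to\infty$.
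\end{proof}

\section{Strong maximum principle}\label{s6}

In this section we show that null lines cannot be confined to a proper subset of $M$. We adapt Hopf's barrier argument to the space of discs.

\begin{prop}\label{SMP}
The union $Z$ of all null lines is either empty or equal to $M$.
\end{prop}

The following lemma plays the role of a uniformly elliptic inequality.

\begin{lma}\label{elliptic}
There is $C_3$ with the following property. Let $\psi:M\to[0,1]$ be smooth, $x_0\in Z$ and $S\ge1$. Then there is $f\in\cD$ with $\psi(f(0))\ge\psi(x_0)$ and
\begin{equation}\label{almost}
|f'(0)|\ge S/e,\qquad E(f)\le e|f'(0)|^2,\qquad \int_\D G\nu(f')\,d\lambda\le1,
\end{equation}
and there is a basis $X_1,\dots,X_n$ of $T^{1,0}_{f(0)}M$ such that
$$C_3^{-1}|c|\le\Big|\sum c_iX_i\Big|\le C_3|c|\quad(c\in\C^n),\qquad \sum_i\p\bar\p\psi(X_i,\bar X_i)\le C_3.$$
\end{lma}

\begin{proof}
For $f\in\cD$ with $f'(0)\ne0$, put
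$$\tau=\log\frac{E(f)}{|f'(0)|^2},\qquad N=\int_\D G\nu(f')\,d\lambda,\qquad x=\log\frac{E(f)}{S^2}.$$
By \eqref{bochner}, \eqref{green} and Jensen's inequality, $\int_\D G|H||f'|^2d\lambda\le\tau$. Together with \eqref{nu}, this gives
$$\tau\ge0,\qquad |\hat Q_h|\le N\le\beta\tau-\hat Q_h.$$
Consider
$$J(f)=\psi(f(0))+\hat Q_h-(\beta+1)\tau-x^2\le\psi(f(0))-N-\tau-x^2.$$
If $\ell$ is a null line with $\ell(0)=x_0$, the disc $\ell(Sz)$ has $J=\psi(x_0)$. Every disc with $J\ge\psi(x_0)$ has $\psi(f(0))\ge\psi(x_0)$ and $N,\tau,|x|\le1$, so it satisfies \eqref{almost}.

Since $|f'|^2$ is subharmonic,
\begin{equation}\label{annulus}
\int_{r_1<|z|<r_2}|f'|^2d\lambda\le2(r_2-r_1)E(f).
\end{equation}
So Lemma \ref{compact} applies to a maximizing sequence with $\Sigma=\emptyset$. The limit has $x\ge-2$, because $E(f)\ge|f'(0)|^2$. As $\beta\ge3$, the function $(\beta+1)x+x^2$ is non-decreasing for $x\ge-2$. Hence the limit $f$ maximizes $J$.

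By \eqref{annulus}, the area of $f$ on $\{|z|>1-1/S\}$ is at most $CS$. On the rest of $\D$ we have $G\ge1/S$, so the integral of $\nu(f')$ there is at most $S$. By \eqref{nu}, Proposition \ref{frame} applies with $CS$ in place of $S$. Let $s_i$ be the resulting fields, and put $X_i=s_i(0)$.

For $|c|=1$, \eqref{bochner} and \eqref{nu} give $\log|\sum c_iX_i|_h^2\le CN\le C$. On the other hand, $\log|X_1\wedge\dots\wedge X_n|_h^2\ge\hat Q_h-1\ge-2$. Together these give the two-sided bound on $\sum c_iX_i$.

Now vary $f$ by $s_i$. Lemma \ref{variation} gives $|\Box\hat Q_h|+|\p_tx|+|\Box x|\le C$. Applying \eqref{bochner} along the curve $t\mapsto f^t(0)$ gives $\Box\log|f'(0)|^2\ge-C|X_i|^2\ge-C$. Since $\Box J\le0$, we conclude that $\p\bar\p\psi(X_i,\bar X_i)\le C$. None of these constants depends on $\psi$ or $S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{SMP}]
The set $Z$ is closed by Ascoli's theorem. Suppose that it has a boundary point, and fix coordinates $w$ around that point. Take $p\notin Z$ close to it. Let $d$ be the Euclidean distance from $p$ to $Z$, attained at $x_0\in Z$. We can make $d$ as small as we like.

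Let $\chi$ be smooth and non-increasing, with $\chi(u)=e^{-Ku}$ on $[0,2]$ and $\chi=0$ on $[4,\infty)$. Put $\psi=\chi(|w-p|^2/d^2)$. At a point with $d/2\le|w-p|\le d$, any basis satisfying the two-sided bound of Lemma \ref{elliptic} has
$$\sum_i\p\bar\p\psi(X_i,\bar X_i)\ge d^{-2}\psi\,(cK^2-CK).$$
Fix $K$ large, and then $d$ so small that the right side exceeds $C_3$.

For each $S$, let $f$ be the disc given by Lemma \ref{elliptic}. The inequality $\psi(f(0))\ge\psi(x_0)$ gives $|f(0)-p|\le d$. By the choice of $K$ and $d$, we must have $|f(0)-p|<d/2$.

Put $F_S(z)=f(z/|f'(0)|)$, defined at least for $|z|<S/e$. Then $|F_S'(0)|=1$, and the circular means of the subharmonic function $|F_S'|^2$ are at most $e$. So a subsequence converges, as $S\to\infty$, to an entire curve $F$ with $|F(0)-p|\le d/2$.

The function $|F'|^2$ is subharmonic on $\C$ with bounded circular means. By \eqref{green} it is harmonic, and being non-negative it is identically $1$. By \eqref{almost}, for fixed $r$ and large $S$,
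$$\int_{|z|<r}\nu(F_S')\,d\lambda\le\frac1{2\log(S/er)}\to0.$$
So $F$ is a null line, which contradicts the definition of $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{main-2}]
If $K_M$ is not ample, then Lemma \ref{exist} and Proposition \ref{SMP} give a null line $f$ through every point. By \eqref{nu}, $H(f')$ and $R^h(f',\bar f',\cdot,\cdot)$ vanish along it. Then \eqref{bochner} with $s=f'$ gives $\nabla_zf'=0$.

Conversely, large discs in such a curve form an Ahlfors sequence with $Q_h=0$, so $K_M$ is not ample. This proves the theorem.

If $H_g$ or $\Ric_h$ is negative at a point, no null line passes through that point. So $K_M$ is ample, and the K\"ahler--Einstein metric exists by the Aubin--Yau theorem.
\end{proof}

\begin{rem}\label{gap}
Assume only that $H_g\le0$. If $K_M$ is not ample, Theorem \ref{crit} and Lemma \ref{taut}(b) still give an Ahlfors current with $K_M\cdot T\le0$, supported on the set where $H_g$ has a zero. The conjecture of Yang and Zheng amounts to excluding such a current when this set is not all of $M$. Condition \eqref{dom} enters only through \eqref{nu}, which we used both to apply Proposition \ref{frame} to discs of large area and to bound the vectors $X_i$ from above.
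\end{rem}

\end{document}
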